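\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\X}{\mathcal X}
\newcommand{\Xs}{\widehat{\mathcal X}}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Coarse median groups without the approximation property]{Coarse median groups without the approximation property: Amalgams and strong property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67, 22D55, 46L07}
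\keywords{Coarse median groups, approximation property, weak amenability, amalgamated free products, strong property (T)}

\begin{abstract}
We construct a finitely presented group which carries a coarsely equivariant coarse median of rank $4$ and fails the approximation property of Haagerup and Kraus. Thus weak amenability, which holds for hyperbolic groups and for cubical groups, does not extend to their common generalisation. The group is built from lattices in products of trees by repeated amalgamation, so the approximation property is not preserved by amalgamated free products. A variant of the construction gives a finitely presented acylindrically hyperbolic group with Lafforgue's strong property (T).
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic groups and groups acting geometrically on CAT(0) cube complexes have many analytic properties in common. Groups in both classes are weakly amenable \cite{Oz,GH,Mi} and act properly by affine isometries on an $L^p$-space with $1<p<\infty$ \cite{Yu,NR}. Bowditch's coarse medians \cite{Bo13} put the two classes in one framework, and two other shared properties are known to extend to it: groups with a coarsely equivariant coarse median of finite rank have rapid decay \cite{Bo14} and are exact \cite{SW}.

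This raises the question of whether such groups are weakly amenable, or at least have the approximation property. The standard exact groups without that property are lattices in simple groups of higher rank \cite{LdS,HdL}, and these are not coarse median \cite{Ha}. (See \cite{Ki} for the completed classification of coarse median lattices.) We will answer the question negatively. The same construction settles two further problems which make no mention of medians. To our knowledge all three were open.

\subsection{The approximation property}

A function $\varphi$ on a discrete group $G$ is a \emph{Herz--Schur multiplier} if $\varphi(gh)=(\xi(h),\eta(g))$ for bounded maps $\xi,\eta$ from $G$ to a Hilbert space. Its norm is the infimum of $\sup\|\xi\|\,\sup\|\eta\|$. Let $Q(G)$ be the completion of $\C[G]$ in the norm
\[
\|f\|_Q=\sup\Big\{\Big|\sum_g f(g)\varphi(g)\Big| : \|\varphi\|\le 1\Big\}.
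\]
The multipliers form the dual of $Q(G)$.

\begin{defn}[Haagerup and Kraus, \cite{HK}]
The group $G$ has the \emph{approximation property} (AP) if the constant function $1$ lies in the weak$^*$ closure of the finitely supported functions.
\end{defn}

\emph{Weak amenability} asks in addition that the approximating net be bounded; see \cite{Ve} for a survey.

\begin{thm}\label{main}
There is a finitely presented group $G$ such that:
\begin{enumerate}
\item $G$ has a coarsely equivariant coarse median of rank $4$;
\item $G$ does not have the AP, and so is not weakly amenable;
\item $G$ has an infinite subgroup which fixes a point in every affine action of $G$ with uniformly bounded linear part on an $L^p$-space, $1<p<\infty$.
\end{enumerate}
\end{thm}

\subsection{Amalgamated free products}

The AP passes to subgroups and extensions \cite{HK}, and hence to free products. It implies exactness, which is preserved by arbitrary amalgamated free products \cite{Dy}. Weak amenability is not so preserved, but the classical example $\Z^2\rtimes\mathrm{SL}_2(\Z)$ has the AP. We settle the intermediate case.

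\begin{thm}\label{amalgam}
There are finitely presented groups $H_0,H_1$ with the AP, and a finitely generated common subgroup $N$, such that $H_0*_NH_1$ does not have the AP.
\end{thm}

The proof locates the amalgam in an explicit finite list of subgroups of the group in Theorem \ref{main}.

\subsection{Strong property (T)}

Let $G$ be finitely generated, with word length $|\cdot|$. Let $\mathcal C_{s,C}(G)$ be the completion of $\C[G]$ for the norm $\sup_\pi\|\pi(f)\|$, where $\pi$ runs over the representations on Hilbert spaces with $\|\pi(g)\|\le Ce^{s|g|}$.

\begin{defn}[Lafforgue, \cite{La}]
The group $G$ has \emph{strong property (T)} if there is $s>0$ such that for every $C\ge1$ the algebra $\mathcal C_{s,C}(G)$ contains a real self-adjoint idempotent which acts in each of these representations as a projection onto the invariant vectors.
\end{defn}

The standard examples are higher rank lattices \cite{La,dlS} and lattices of $\widetilde A_2$-buildings \cite{LSW}. Lafforgue showed that infinite hyperbolic groups never have the property, and Lajoinie-Mazel \cite{LM} extended this to relatively hyperbolic groups. The obstruction does not extend to acylindrically hyperbolic groups.

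\begin{thm}\label{strongT}
There is a finitely presented acylindrically hyperbolic group with strong property (T). It fixes a point in every affine action with uniformly bounded linear part on an $L^p$-space, $1<p<\infty$.
\end{thm}

The closest earlier result we know is that of Minasyan and Osin \cite{MO19}. They found a finitely generated acylindrically hyperbolic group with the fixed point property for isometric actions on all these spaces.

\subsection{The method and its sources}

Our groups act on CAT(0) cube complexes with infinite stabilisers, and we have no formula for their word metrics. We therefore follow the principle of Niblo, Wright and Zhang \cite{NWZ} that in bounded geometry one can count points instead of measuring distances. The coarse median axioms are deduced from a finiteness statement, and the rank is read from the cardinalities of intervals using their growth theorem. The median itself is assembled from projections, in the manner of the Behrstock--Minsky centroid \cite{BM}.

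The analysis follows Lafforgue's scheme \cite{La}, adapted to the AP in \cite{LdS}: one finds a sequence of probability measures which escapes to infinity and is nevertheless Cauchy. Comparing products of averages by means of Heisenberg relations is an idea found in \cite{Op,dLdS}. We replace the Heisenberg groups by a lattice in a product of two trees, multiplied by a finite abelian group. The lattice comes from an affine bireversible automaton of the kind studied in \cite{BDR,SS}. The new point is that four of these finite centres can generate the very words over which one averages, without destroying non-positive curvature.

\subsection{Outline of the paper}

Section \ref{prelim} collects background. In Section \ref{construction} we construct two groups, $G_8$ and $G_{12}$, and in Section \ref{averages} we prove the analytic estimate for both. Section \ref{median} builds the coarse median on $G_8$ and computes its rank, which completes Theorem \ref{main}. Theorems \ref{amalgam} and \ref{strongT} are proved in Section \ref{applications}.

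\section{Preliminaries}\label{prelim}

\subsection{Coarse medians and rank}

Let $G$ be a finitely generated group with word metric $d$. By \cite[Theorem 3.1]{NWZ4}, a ternary operator on $G$ is a \emph{coarse median} provided that it is symmetric, that $\ang{x,x,y}=x$, and that:
\begin{itemize}
\item[(C1)] $d(\ang{x,y,z},\ang{x',y,z})$ is bounded by an affine function of $d(x,x')$;
\item[(C2)] $d(\ang{\ang{x,y,z},y,w},\ang{x,y,\ang{z,y,w}})$ is uniformly bounded.
\end{itemize}
It is \emph{coarsely equivariant} if $d(g\ang{x,y,z},\ang{gx,gy,gz})$ is uniformly bounded. Its \emph{intervals} are the sets $[x,y]=\{\ang{x,z,y}:z\in G\}$. We use Bowditch's notion of rank only through the following result.

\begin{thm}[Theorem 4.15, \cite{NWZ}]\label{growth}
A coarse median on $G$ has rank at most $n$ if and only if $\sharp[x,y]\le p(d(x,y))$ for some function $p$ with $p(r)/r^{n+1}\to0$ as $r\to\infty$.
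\end{thm}

\subsection{Cube complexes}

For a CAT(0) cube complex $\X$, let $\Xs$ be the $1$-skeleton of its cubical subdivision. This is a median graph whose vertices are the cubes of $\X$ and whose edges are the inclusions of codimension one. We call its hyperplanes \emph{walls}; each hyperplane of $\X$ gives two walls. We regard a convex subcomplex $D\subseteq\X$ also as a convex subset of $\Xs$.

A hyperplane $h$ of $\X$ \emph{borders} $D$ if it is dual to an edge with exactly one endpoint in $D$. We then write $h^+$ for the set of cubes which do not lie entirely on the same side of $h$ as $D$. This is a halfspace of $\Xs$ disjoint from $D$, and any cube with a face in $h^+$ belongs to $h^+$.

\begin{lem}\label{border}
Let $D$ be a non-empty convex subcomplex of $\X$.
\begin{enumerate}
\item Every non-empty convex subset of $\Xs$ disjoint from $D$ lies in $h^+$ for some $h$ bordering $D$.
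\item If $h\ne k$ border $D$ and $h^+\cap k^+\ne\emptyset$, then $h$ and $k$ cross in a square with a vertex in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The wall dual to the first edge of a shortest path from $D$ to the convex set separates the two sets. Its far side has the form $h^+$.

(2) Some vertex $u$ of $\X$ is separated from $D$ by both hyperplanes. Let $v$ be its nearest vertex in $D$, and let $ww'$ be an edge dual to $h$ with $w\in D$. The median of $u,v,w$ is $v$, and the median of $u,v,w'$ lies beyond $h$. So these medians span an edge at $v$ dual to $h$. The same holds for $k$. Both edges point towards $u$, so they span a square.
\end{proof}

\subsection{Graph products}

Let $W$ be a graph product of finite cyclic groups over a finite graph $\Lambda$. We identify each vertex with a generator of its group, and write $\ab_\lambda:W\to\ang{\lambda}$ for the natural retraction. For sets of vertices we have $\ang V\cap\ang{V'}=\ang{V\cap V'}$. Cosets of the subgroups $\ang V$ are gated in the quasi-median Cayley graph of $W$, so finitely many such cosets which meet pairwise have a common element \cite{Ge}.

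For $J\subseteq V$ put
\[
W(V,J)=\{g\in\ang V:\ab_\lambda(g)=1\text{ for all }\lambda\notin J\}.
\]
Then $W(V,J)\cap W(V',J')=W(V\cap V',J\cap J')$, and $W(V,\emptyset)$ is trivial when $V$ is a clique.

\begin{lem}\label{helly}
Finitely many cosets $g_kW(V_k,J_k)$ which meet pairwise have a common element.
\end{lem}

\begin{proof}
The cosets $g_k\ang{V_k}$ have a common element, so after translating we may assume $g_k\in\ang{V_k}$ for all $k$. For each vertex $\lambda$, the values $\ab_\lambda(g_k)$ with $\lambda\notin J_k$ all agree, because the cosets meet pairwise. Call this value $t_\lambda$, and put $t_\lambda=1$ if there is no such $k$. If $t_\lambda\neq1$ then $\lambda$ lies in every $V_k$. Hence $\prod_\lambda t_\lambda$, taken in any order, lies in every coset.
\end{proof}

\subsection{Acylindrical hyperbolicity}

The next two results are needed only for Theorem \ref{strongT}. Recall that a loxodromic element $g$ is \emph{WPD} if for every point $p$ and every $r$ there is $n$ such that only finitely many group elements move both $p$ and $g^np$ by at most $r$.

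\begin{thm}[Theorems A and B, \cite{BBF}]\label{bbf}
Let $G$ act isometrically on a disjoint union of trees $R_v$, and let $\pi_v(u)\subseteq R_v$, for $u\ne v$, be an equivariant family of non-empty, uniformly bounded sets. Put $d_v(u,w)=\operatorname{diam}(\pi_v(u)\cup\pi_v(w))$. Suppose there is $c$ such that $\min\{d_v(u,w),d_u(v,w)\}\le c$ for all distinct $u,v,w$, and such that each set $\{v:d_v(u,w)>c\}$ is finite.

Then $G$ acts on a quasi-tree in which the $R_v$ embed equivariantly and isometrically, with uniformly bounded nearest point projections to one another.
\end{thm}

\begin{thm}[Osin, Hull]\label{hull}
Let $G$ be finitely presented. Let $W\le G$ be a subgroup which is not virtually cyclic, normalises no non-trivial finite subgroup of $G$, and contains a loxodromic WPD element for an action of $G$ on a hyperbolic space. Then $G$ has a finitely presented acylindrically hyperbolic quotient onto which $W$ surjects.
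\end{thm}

Indeed, \cite[Theorems 1.1 and 1.4]{Os} show that $W$ is suitable in the sense of Hull. One then applies \cite[Theorem 1.5]{Hu} to a finite generating set of $G$; the quotient constructed there has one new relator for each generator.

\section{A cube of groups}\label{construction}

\subsection{A lattice in a product of two trees}

Let $\F$ be the field with $11$ elements. Let $F_a$ and $F_b$ be free on the letters $a_s$ and $b_t$ respectively, where $s,t\in\F\cup\{*\}$. Let $\Gamma_0$ be the quotient of $F_a*F_b$ in which $a_*$ commutes with $F_b$, $b_*$ commutes with $F_a$, and
\begin{equation}\label{square}
a_sb_t=b_{s+t}\,a_{s-t}\qquad(s,t\in\F).
\end{equation}
Any two adjacent sides of a square (\ref{square}) determine $s$ and $t$, so the link in the presentation complex is complete bipartite. Hence $\Gamma_0$ acts simply transitively on the vertices of the product of the Cayley trees of $F_b$ and $F_a$. Moreover each element has a unique expression in $F_aF_b$ and a unique expression in $F_bF_a$ \cite{Wi,BMo}.

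Let $A\le F_a$ and $B\le F_b$ consist of the words of even length. Then $\Gamma=AB=BA$ is a subgroup of index $4$ in $\Gamma_0$.

Let $T$ be the barycentric subdivision of the Cayley tree of $F_b$, with edges of length one. Its \emph{base edge} is the first half of the edge from $1$ to $b_*$. Since $F_a$ fixes $1$ and commutes with $b_*$, it fixes the base edge. Define $T'$ and its base edge in the same way from $F_a$; that edge is fixed by $F_b$.

\begin{lem}\label{K}
The group $K=\Z/24*\Z/2$ acts on $T$ as on its Bass--Serre tree, with the two factors fixing the two ends of the base edge, and with $[K,K]=B$. The same holds for $T'$ and $A$.
\end{lem}

\begin{proof}
Order the twelve generators of $F_b$. Let $\rho$ send each to the next, and the last to the inverse of the first. Then $F_b\rtimes\ang\rho$ acts simply transitively on the edges of $T$. The ends of the base edge have stabilisers $\ang\rho\cong\Z/24$ and $\ang{b_*\rho^{12}}\cong\Z/2$, so this group is $K$. The map $b\rho^k\mapsto(k,|b|\bmod2)$ is a surjection onto $\Z/24\times\Z/2$ with kernel $B$. Comparing orders, it is the abelianisation.
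\end{proof}

For $\mathbf s,\mathbf t\in\F^n$ write $a_{\mathbf s}=a_{s_1}\cdots a_{s_n}$ and $b_{\mathbf t}=b_{t_1}\cdots b_{t_n}$. By (\ref{square}) and uniqueness of expressions, $a_{\mathbf s}b_{\mathbf t}=b_{\mathbf t'}a_{\mathbf s'}$ for a permutation $(\mathbf s,\mathbf t)\mapsto(\mathbf s',\mathbf t')$ of $\F^n\times\F^n$.

\begin{lem}\label{linear}
We have $\mathbf t'=L_1\mathbf s+L_2\mathbf t$, where $L_1$ and $L_2$ are invertible linear maps.
\end{lem}

\begin{proof}
Identify $\mathbf t$ with $\sum_k t_kz^{k-1}\in\F[z]/(z^n)$, and put $r=1-z/(1-z)$. Moving one letter $a_s$ across $b_{\mathbf t}$ replaces $t_k$ by $s+t_k-\sum_{l<k}t_l$. That is, it replaces $\mathbf t$ by $r\mathbf t+s/(1-z)$. Therefore
\[
\mathbf t'=(1-z)^{-1}\sum_{k=1}^n s_kr^{k-1}+r^n\mathbf t .
\]
Here $r$ is a unit. Also $r-1$ is $z$ times a unit, so $1,r,\dots,r^{n-1}$ is a basis.
\end{proof}

\subsection{The vertex groups}

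Let $\Lambda_{12}$ have vertices $x_j,y_j$ for $0\le j\le5$, partitioned into the sets
\begin{align*}
J_1&=\{x_0,x_3,x_4\},& J_2&=\{y_0,y_3,y_4\},\\
J_3&=\{x_1,x_2,x_5\},& J_4&=\{y_1,y_2,y_5\}.
\end{align*}
Two distinct vertices are joined in each of the following cases:
\begin{itemize}
\item they lie in the same $J_i$;
\item their subscripts are distinct elements of $\{1,2,3,4\}$;
\item their subscripts form one of the pairs $\{0,1\},\{0,2\},\{3,5\},\{4,5\}$.
\end{itemize}
Let $\Lambda_8$ be obtained by deleting $x_0,y_0,x_5,y_5$, from the graph and from the sets $J_i$. Until the end of Section \ref{averages}, $\Lambda$ denotes either graph.

Let $W$ be the graph product over $\Lambda$ in which each $x_j$ has order $24$ and each $y_j$ has order $2$. For $1\le i\le4$ put
\[
K_i=\ang{x_i,y_i}\cong K,\qquad B_i=[K_i,K_i]\cong B,\qquad C_i=\ang{J_i}.
\]
The $K_i$ commute pairwise, and the $C_i$ are finite abelian groups which generate $W$. The essential feature is the following.
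\begin{itemize}
\item[($\star$)] The subgroup $\ang{C_1,C_2}$ commutes with $K_1K_2$ and contains $K_3K_4$. The subgroup $\ang{C_3,C_4}$ commutes with $K_3K_4$ and contains $K_1K_2$.
\end{itemize}

Let $\Theta=\{13,14,23,24\}$, regarded as the edge set of a $4$-cycle on $\{1,2,3,4\}$. Write $\st(i)$ for the pair of edges at $i$, and $\bar e$ for the edge opposite $e$. Put $V_i=\{x_i,y_i\}\cup J_i$ and
\[
E_i=W(V_i,J_i)=B_i\times C_i,\qquad E_{ij}=W(V_i\cup V_j,J_i\cup J_j)\quad(ij\in\Theta).
\]
For $S\subseteq\Theta$ put $W_S=\bigcap_{e\in S}E_e$, with $W_\emptyset=W$.

\begin{lem}\label{intersections}
We have $W_{\st(i)}=E_i$, and $W_S=1$ whenever $S$ contains two opposite edges.
\end{lem}

\begin{proof}
The $J_i$ are disjoint and $V_1\cap V_2=V_3\cap V_4=\emptyset$, which gives the first claim. If $ij$ and $kl$ are opposite, then $(V_i\cup V_j)\cap(V_k\cup V_l)$ consists of one vertex with each of the subscripts $1,2,3,4$. This is a clique, which gives the second.
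\end{proof}

Let $W'$ be a second copy of $W$, with subgroups $K_i',C_i',E_i',W'_S$. Write $A_i=[K_i',K_i']$, and identify it with $A$ by Lemma \ref{K}.

The finite abelian group $Z_i=C_i\times C_i'$ is generated by at most six elements. Choose a map $f_i:\F\to Z_i$ with $f_i(0)=f_i(1)=1$ whose image generates $Z_i$. Let $\tau_i:F_b\to Z_i$ be the homomorphism with $b_t\mapsto f_i(t)$ and $b_*\mapsto1$. Put $\Gamma_i=\Gamma\times Z_i$, and embed $E_i$ and $E_i'$ in $\Gamma_i$ by
\begin{equation}\label{twist}
(b,c)\mapsto(b,\tau_i(b)c),\qquad(a,c')\mapsto(a,c').
\end{equation}
Then $E_i\cap E_i'=1$ and $E_iE_i'=\Gamma_i$.

\begin{defn}
Let $G$ be the quotient of $W*W'*\Gamma_1*\cdots*\Gamma_4$ obtained by identifying the two copies of each $E_i$ and the two copies of each $E_i'$. We write $G_8$ or $G_{12}$ to specify the graph.
\end{defn}

The group $G$ is finitely presented. We give it the word metric $d$ defined by the vertex generators of $W$ and $W'$.

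\subsection{Non-positive curvature}

Let $\Box=[0,1]^\Theta$. Its vertices are the subsets of $\Theta$, and its faces are the intervals $[S,U]$ with $S\subseteq U$. The symmetry $S\mapsto S^\dagger=\{e:\bar e\notin S\}$ reverses inclusion and fixes each $\st(i)$. Assign to the faces the groups
\[
G_{[S,U]}=W_U\cdot W'_{S^\dagger}.
\]
By Lemma \ref{intersections}, the first factor is trivial unless $U$ is contained in some $\st(i)$, and the second is trivial unless $S$ contains some $\st(i)$. So both are non-trivial only when $S=U=\st(i)$, and then the product means $\Gamma_i$. With the natural inclusions this is a simple complex of groups over $\Box$, whose direct limit is $G$.

\begin{prop}\label{develop}
The groups $G_f$ embed in $G$, and $G$ acts on a CAT(0) cube complex $\X$ with strict fundamental domain $\Box$ and face stabilisers $G_f$.
\end{prop}

\begin{proof}
By \cite[Theorem II.12.28]{BH} and Gromov's link condition, it suffices to show that the link of each vertex $S$ in its local development is a flag simplicial complex.

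In each case below, the group of a face at $S$ is the intersection of the groups of its edges at $S$. The link is therefore the nerve of the family of cosets in $G_S$ of the four edge groups. So we must check that cosets which meet pairwise have a common element.
\begin{itemize}
\item If $S=\emptyset$, the edge groups are the $E_e\le W$, and Lemma \ref{helly} applies.
\item If $S=\{e\}$, the edge groups are the groups $E_e\cap E_{e'}$ with $e'\in\Theta$, and Lemma \ref{helly} applies again.
\item If $S=\st(i)$, the edge groups are $E_i,E_i,E_i',E_i'$. A family of cosets meeting pairwise then contains at most two distinct sets.
\item If $S$ is a pair of opposite edges, then $G_S=1$.
\end{itemize}
The remaining vertices are treated like the first two, using $\dagger$.
\end{proof}

The stabiliser of $\Box$ is trivial, so we identify $g\in G$ with the \emph{chamber} $g\Box$. An element fixing two opposite vertices of $\Box$ fixes $\Box$, so $W\cap W'=1$. Each hyperplane has a \emph{type} in $\Theta$, and hyperplanes of the same type do not cross.

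For a face $f$ of $\Box$, let $\X_f$ be the component containing $f$ of its preimage under the quotient map $\X\to\Box$. It is locally convex, hence convex. Its stabiliser $H_f$ acts on it with strict fundamental domain $f$. Since $\X_f$ is simply connected, $H_f$ is the direct limit of the groups of the faces of $f$ \cite[II.12.21]{BH}.

\section{Averages over positive words}\label{averages}

\subsection{Negligible sequences}

Write $\E$ for the average over a finite set. For a finite matrix $m$, let $\|m\|_p$ be the norm of the operator $\xi\mapsto\E_b m(\cdot,b)\xi(b)$ between the $L^p$-spaces of the uniform probability measures.

\begin{defn}
Let $\mathcal S(\varepsilon,R)\subseteq\C[G]$ be the absolutely convex hull of the elements $\E_{a,b}m(a,b)\,g_ah_b$, where $|m(a,b)|\le1$, $\|m\|_2\le\varepsilon$, and $g_a,h_b\in G$ have length at most $R$.
\end{defn}

\begin{lem}\label{norms}
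Let $f\in\mathcal S(\varepsilon,R)$. Then $\|f\|_Q\le\varepsilon$. If $\pi$ is a representation of $G$ on an $L^p$-space, $1<p<\infty$, then
\[
\|\pi(f)\|\le\varepsilon^{\kappa}\max_{|g|\le R}\|\pi(g)\|^2,\qquad\text{where }\kappa=2\min\{1/p,\,1-1/p\}.
\]
\end{lem}

\begin{proof}
We may take $f=\E m(a,b)g_ah_b$. By Fubini's theorem, $m$ has the same norm on $L^p$-valued functions as on scalar ones. With $p=2$ this gives
\[
\big|\E m(a,b)\,(\xi(h_b),\eta(g_a))\big|\le\varepsilon\sup\|\xi\|\sup\|\eta\|,
\]
which is the first claim. For the second, the Riesz--Thorin theorem gives $\|m\|_p\le\varepsilon^\kappa$. For a vector $v$ we then have
\begin{align*}
\|\pi(f)v\|&\le\max_a\|\pi(g_a)\|\;\E_a\big\|\E_b m(a,b)\pi(h_b)v\big\|\\
&\le\max_a\|\pi(g_a)\|\;\varepsilon^\kappa\max_b\|\pi(h_b)v\|.\qedhere
\end{align*}
\end{proof}

Let $\theta$ be the maximum of $|\E_{t\in\F}\chi(f_i(t))\psi(t)|$ over all $i$, all non-trivial characters $\chi$ of $Z_i$ and all additive characters $\psi$ of $\F$. Then $\theta<1$. Otherwise some function $\chi(f_i(t))\psi(t)$ would be constant. Its values at $0$ and $1$ would force $\psi=1$, and then $\chi$ would be trivial on a generating set.

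From now on $n$ runs over the positive even integers. A sequence $(\zeta_n)$ in $\C[G]$ is \emph{negligible} if there is $L$ such that
\[
\zeta_n\in n^L\,\mathcal S(\theta^n,Ln)\quad\text{for all }n.
\]
We write $\zeta_n\approx\zeta_n'$ when the difference is negligible. Negligible sequences form a vector space which is stable under the shift $n\mapsto n+2$. It is also stable under multiplication, on either side, by any sequence with polynomially bounded $\ell^1$-norms and supports in balls of radius $O(n)$.

\subsection{The main estimate}

Let $\beta_{i,n}\in\C[B_i]$ be the average of the words $b_{\mathbf t}$, and let $\alpha_{i,n}\in\C[A_i]$ be the average of the words $a_{\mathbf s}$, where $\mathbf s,\mathbf t\in\F^n$.

\begin{lem}\label{centre}
For $c\in Z_i$, the sequence $(1-c)\beta_{i,n}\alpha_{i,n}=\beta_{i,n}\alpha_{i,n}(1-c)$ is negligible.
\end{lem}

\begin{proof}
Write $\tilde b_{\mathbf t}$ for the image of $b_{\mathbf t}\in B_i$ in $\Gamma_i$. By (\ref{twist}),
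\[
\tilde b_{\mathbf t'}\,a_{\mathbf s'}=\tau_i(b_{\mathbf t'})\,\tau_i(b_{\mathbf t})^{-1}\,a_{\mathbf s}\,\tilde b_{\mathbf t}.
\]
For a character $\chi$ of $Z_i$, let $p_\chi\in\C[Z_i]$ be the corresponding idempotent, so that $zp_\chi=\chi(z)p_\chi$ for $z\in Z_i$. Put $\Phi(\mathbf t)=\prod_k\chi(f_i(t_k))$. Averaging over $(\mathbf s,\mathbf t)$ and using Lemma \ref{linear}, we get
\[
p_\chi\,\beta_{i,n}\alpha_{i,n}=p_\chi\E_{\mathbf s,\mathbf t}\Phi(L_1\mathbf s+L_2\mathbf t)\,\overline{\Phi(\mathbf t)}\;a_{\mathbf s}\tilde b_{\mathbf t}.
\]
The $2$-norm of a matrix is unchanged by permuting rows and columns, or by multiplying columns by scalars of modulus one. Since $L_1$ and $L_2$ are invertible, the matrix here has the norm of convolution by $\Phi$ on $\F^n$. This is the largest modulus of a Fourier coefficient of $\Phi$, which is at most $\theta^n$ when $\chi\ne1$. Finally, $1-c=\sum_{\chi\ne1}(1-\chi(c))p_\chi$.
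\end{proof}

Put
\[
u_n=\beta_{1,n}\beta_{2,n},\quad v_n=\alpha_{1,n}\alpha_{2,n},\quad
\hat u_n=\beta_{3,n}\beta_{4,n},\quad \hat v_n=\alpha_{3,n}\alpha_{4,n},
\]
and let $\nu_n=u_nv_n$. Since $W\cap W'=1$, this is the uniform probability measure on a set of $11^{4n}$ elements.

\begin{prop}\label{cauchy}
We have $\nu_{n+2}\approx\nu_n$, and $w\nu_n\approx\nu_n$ for every $w\in W$.
\end{prop}

\begin{proof}
For $c\in C_1$ and $c'\in C_1'$, property ($\star$) gives
\begin{align*}
(1-c)\nu_n&=\beta_{2,n}\cdot(1-c)\beta_{1,n}\alpha_{1,n}\cdot\alpha_{2,n},\\
\nu_n(1-c')&=\beta_{2,n}\cdot\beta_{1,n}\alpha_{1,n}(1-c')\cdot\alpha_{2,n}.
\end{align*}
Both sequences are negligible by Lemma \ref{centre}. Exchanging the indices $1$ and $2$ gives the same conclusion for $c\in C_2$ and $c'\in C_2'$.

By ($\star$), each element in the support of $\hat u_n$ is a product $c_1\cdots c_k$ of $k=O(n)$ elements of $C_1\cup C_2$. Since $1-c_1\cdots c_k=\sum_jc_1\cdots c_{j-1}(1-c_j)$, we can write
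\[
1-\hat u_n=\sum_{c\in C_1\cup C_2}h_{c,n}(1-c),
\]
where $h_{c,n}$ has $\ell^1$-norm $O(n)$ and support in a ball of radius $O(n)$. The mirror image of this formula holds for $1-\hat v_n$. Taking either $n'=n$ or $n'=n+2$, we obtain the first step in
\[
u_{n'}v_{n'}\;\approx\;\hat u_n\,u_{n'}v_{n'}\,\hat v_n\;=\;u_{n'}\,\hat u_n\hat v_n\,v_{n'}\;\approx\;\hat u_n\hat v_n .
\]
The equality holds because the $K_i$ commute pairwise, as do the $K_i'$. The last step is proved like the first, with $\{1,2\}$ and $\{3,4\}$ exchanged.

Thus $\nu_{n+2}\approx\hat u_n\hat v_n\approx\nu_n$. We have seen that $c\nu_n\approx\nu_n$ for $c\in C_1\cup C_2$. In the same way $c\,\hat u_n\hat v_n\approx\hat u_n\hat v_n$, and hence $c\nu_n\approx\nu_n$, for $c\in C_3\cup C_4$. These four groups generate $W$.
\end{proof}

\begin{cor}\label{analytic}
\begin{enumerate}
\item $G$ does not have the AP.
\item There is $s>0$ such that for every $C\geq1$ the sequence $\nu_n$ converges in $\mathcal C_{s,C}(G)$ to an element $P$ with $wP=P$ for all $w\in W$.
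\item $W$ fixes a point in every affine action of $G$ with uniformly bounded linear part on an $L^p$-space, $1<p<\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose one $L$ which works for $\nu_{n+2}-\nu_n$, and for $w\nu_n-\nu_n$ as $w$ runs over the generators of $W$. We apply Lemma \ref{norms} to these sequences.

(1) Their $Q$-norms are at most $n^L\theta^n$, which is summable. So $\nu_n$ converges to some $\omega\in Q(G)$. The atoms of $\nu_n$ tend to zero, so $\omega$ annihilates every finitely supported function. But $\omega$ takes the value $1$ on the constant function $1$.

(2) Their norms in $\mathcal C_{s,C}(G)$ are at most $C^2n^L(e^{2sL}\theta)^n$. Choose $s$ with $e^{2sL}\theta<1$.

(3) Complexify if necessary, and extend the affine action on $L^p\times\{1\}$ to a linear representation $\pi$ on the $L^p$-space $L^p\oplus_p\C$. Then $\|\pi(g)\|=O(1+|g|)$, so the images of our sequences have norm $O(n^{L+2}\theta^{\kappa n})$. Hence $\pi(\nu_n)(0,1)$ converges to a $W$-fixed point of $L^p\times\{1\}$.
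\end{proof}

\section{The coarse median and its intervals}\label{median}

In this section $G=G_8$, so that $W=K_1\times K_2\times K_3\times K_4$. Writing $X=\Z/24$ and $Y=\Z/2$ for the free factors of $K$, we have
\begin{equation}\label{table}
\begin{aligned}
E_{13}&=BX\times X\times BX\times X,&\qquad E_{14}&=BY\times Y\times X\times BX,\\
E_{23}&=X\times BX\times BY\times Y,& E_{24}&=Y\times BY\times Y\times BY.
\end{aligned}
\end{equation}

\subsection{Mirrors and projections}

Consider the eight squares $q_i=[\emptyset,\st(i)]$ and $q_i'=[\st(i),\Theta]$ of $\Box$. If $q$ is one of them, a \emph{mirror of type $q$} is a translate of $\X_q$. Distinct mirrors of the same type are disjoint, and a chamber $g$ meets $\X_q$ exactly when $g\in H_q$.

The group $H_{q_i}=W*_{E_i}\Gamma_i$ acts on $T$: let $W$ act through $K_i$ and $\Gamma_i$ through $\Gamma$, and note that these actions agree on $E_i$. Likewise $H_{q_i'}$ acts on $T'$. Translating, we attach a tree $T_D$ equivariantly to each mirror $D$.

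\begin{lem}\label{geometric}
The stabiliser of a cube $f$ of $\X$ acts properly and cocompactly on $\prod_{D\supseteq f}T_D$.
\end{lem}

\begin{proof}
We may assume that $f=[S,U]$ is a face of $\Box$. If $f$ is the vertex $\st(i)$, this is the action of $\Gamma\times Z_i$ on $T\times T'$. Otherwise, if $U$ is $\emptyset$, $\{ij\}$ or $\st(i)$, it is the action of $W$, $E_{ij}$ or $E_i$ on four, two or one copies of $T$. These actions are proper and cocompact by (\ref{table}) and the formula $E_i=B_i\times C_i$. The faces of the squares $q_i'$ are treated symmetrically. All other faces have trivial stabiliser and lie in no mirror.
\end{proof}

Let $h_e$ be the hyperplane of type $e$ which crosses $\Box$. The hyperplanes bordering $\X_{q_i}$ are the $gh_e$ with $g\in H_{q_i}$ and $e\notin\st(i)$. By (\ref{table}), the projection of $E_e$ to $K_i$ is $X$ for one of these two types and $Y$ for the other. Let $p_e$ be the end of the base edge of $T$ which it fixes.

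\begin{lem}\label{position}
The rule $\pos(gh_e)=gp_e$ is well defined on the hyperplanes bordering $\X_{q_i}$. If $h$ and $k$ border $\X_{q_i}$ and $h^+\cap k^+\ne\emptyset$, then $\pos(h)$ and $\pos(k)$ are equal or adjacent.
\end{lem}

\begin{proof}
Let $N$ be the stabiliser of $h_e$ in $H_{q_i}$. The intersection of $\X_{q_i}$ with the carrier of $h_e$ is convex, hence connected, and it is the union of the squares $gq_i$ with $g\in N$. If two of these squares share a vertex, their chambers share the unique edge at that vertex dual to $h_e$. So $N$ is generated by the groups of the four edges of $\Box$ of type $e$ which meet $q_i$.

Three of these groups lie in $E_e$. The fourth is $E_i'$, which acts on $T$ through $A$ and so fixes the base edge. Hence $N$ fixes $p_e$, which proves the first claim.

If $h\ne k$ and $h^+\cap k^+\ne\emptyset$, then by Lemma \ref{border}(2) both hyperplanes cross a chamber $g\in H_{q_i}$. Their positions are the two ends of the translate of the base edge by $g$.
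\end{proof}

The same argument applies to $q_i'$, since $E_i$ acts on $T'$ through $B$. Translating gives a map $\pos_D$ for every mirror $D$. For a chamber $g$, the set
\[
\{\pos_D(h): h\text{ borders }D,\ g\in h^+\}
\]
consists of one vertex or of two adjacent vertices. Let $\pi_D(g)\in T_D$ be its midpoint, and let $d_D(x,y)$ be the distance between $\pi_D(x)$ and $\pi_D(y)$. These projections are equivariant and have the following properties.
\begin{itemize}
\item[(P1)] If $h$ borders $D$, every chamber in $h^+$ projects within $1/2$ of $\pos_D(h)$. In particular $d_D(x,y)\le1$ if $x,y$ lie in a convex subset of $\Xs$ disjoint from $D$, or if they share a face not contained in $D$.
\item[(P2)] For a cube $f$, the map $(\pi_D)_{D\supseteq f}$ from the chambers containing $f$ to $\prod_{D\supseteq f}T_D$ has coarsely dense image, and the preimage of a ball of radius $r$ has cardinality bounded in terms of $r$. The constants do not depend on $f$.
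\end{itemize}
The second sentence of (P1) follows from Lemma \ref{border}(1). For (P2), the stabiliser of $f$ acts simply transitively on the chambers containing $f$, so the map is an orbit map for the action in Lemma \ref{geometric}.

\subsection{A finiteness lemma}

Let $\hat d$ be the metric of $\Xs$. If $s$ is one of our generators of $G$, the chambers $1$ and $s$ share a vertex, so $\hat d(1,s)\le8$. Also $d_D(1,s)\le1$ for every $D$. This follows from (P1) when $D$ does not contain that vertex, and otherwise holds because $s$ fixes an end of the base edge. So $d_D\le d$, and
\[
\delta(x,y)=\max\Big\{\hat d(x,y),\ \sup_Dd_D(x,y)\Big\}
\]
is a left invariant metric on $G$ with $\delta\le8d$. Fix $c\ge4$ such that the image in (P2) is $c$-dense for the supremum metric.

\begin{lem}\label{finite}
Balls for $\delta$ are finite. Hence a bound on $\delta(x,y)$ implies a bound on $d(x,y)$.
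\end{lem}

\begin{proof}
We show by induction on $k$ that for every $r$ the set
\[
\Omega(k,r)=\{g:\hat d(1,g)\le k,\ d_D(1,g)\le r\text{ for all }D\}
\]
is finite. For $k=0$ it is $\{1\}$.

Let $1\ne g\in\Omega(k,r)$. The faces of $\Box$ form a convex subset of $\Xs$. Let $f$ be the nearest of them to $g$, and let $f'$ be the next vertex on a geodesic from $f$ to $g$. Since $f'$ is not a face of $\Box$, it contains $f$ with codimension one. By (P2) there is a chamber $x\supseteq f'$ with $d_D(1,x)\le c$ for all $D\supseteq f'$.

Suppose that $D$ contains $f$ but not $f'$. Then the edge from $f$ to $f'$ enters $h^+$ for some $h$ bordering $D$. Both $g$ and $x$ lie in $h^+$, so $d_D(1,x)\le r+1$ by (P1).

Thus $d_D(1,x)\le r+c$ for all $D\supseteq f$. By (P2), $x$ lies in a finite set depending only on $r$. For the other mirrors, $d_D(1,x)\le1$ by (P1). Finally,
\[
\hat d(x,g)\le(4-\dim f')+\hat d(f',g)=(4-\dim f)+\hat d(f,g)-2=\hat d(1,g)-2.
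\]
So $x^{-1}g\in\Omega(k-1,2r+c)$, which is finite.
\end{proof}

\subsection{The median}

Given $x,y,z\in G$, let $f$ be their median in $\Xs$, and let $m_D$ be the median of their projections to $T_D$. By (P2), we can choose a chamber $\ang{x,y,z}$ containing $f$ whose projection is within $c$ of $m_D$ for every $D\supseteq f$. We make this choice independently of the order of $x,y,z$. If $x=y$ then $f$ is the chamber $x$, so $\ang{x,x,z}=x$.

\begin{prop}\label{coarsemedian}
This operator is a coarsely equivariant coarse median on $(G,d)$.
\end{prop}

\begin{proof}
Suppose that $D$ does not contain $f$, so that $f\in h^+$ for some $h$ bordering $D$. The halfspace $h^+$ contains at least two of $x,y,z$, and it contains $\ang{x,y,z}$. By (P1), both $m_D$ and $\pi_D(\ang{x,y,z})$ lie within $1/2$ of $\pos_D(h)$.

Hence in $\Xs$, and in \emph{every} tree $T_D$, the image of $\ang{x,y,z}$ lies within $c$ of the median of the images of $x,y,z$. Those medians are equivariant, are $1$-Lipschitz in each variable, and satisfy the identity in (C2) exactly. So the two points in (C2) are at $\delta$-distance at most $4c$, and
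\begin{align*}
\delta(g\ang{x,y,z},\ang{gx,gy,gz})&\le2c,\\
\delta(\ang{x,y,z},\ang{x',y,z})&\le2c+8\quad\text{if }d(x,x')=1.
\end{align*}
Lemma \ref{finite} turns these into bounds for $d$. This gives (C2) and coarse equivariance. Summing the last bound along a geodesic gives (C1).
\end{proof}

\subsection{Interval growth and rank}

Fix distinct $x,y\in G$. Put $\ell=d(x,y)$ and $w_D=\max\{d_D(x,y)-3,\,0\}$.

\begin{lem}\label{sum}
We have $\sum_Dw_D\le8\ell$.
\end{lem}

\begin{proof}
Say that $D$ \emph{detects} a chamber $z$ if $d_D(x,y)$, $d_D(x,z)$ and $d_D(z,y)$ all exceed $1$. Two distinct mirrors of the same type are separated by a wall of $\Xs$. Two of $x,y,z$ lie on the same side of that wall, and this side is disjoint from one of the mirrors. By (P1), that mirror does not detect $z$. So each $z$ is detected by at most eight mirrors.

As $z$ moves along a word geodesic from $x$ to $y$, the number $d_D(x,z)$ goes from $0$ to $d_D(x,y)$ in steps of size at most $1$. It therefore lies strictly between $1$ and $d_D(x,y)-1$ for at least $w_D$ interior vertices $z$. Each of these is detected by $D$.
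\end{proof}

\begin{prop}\label{rank}
We have $\sharp[x,y]=O(d(x,y)^4)$, and the coarse median has rank $4$.
\end{prop}

\begin{proof}
Let $I$ be the interval between $x$ and $y$ in $\Xs$. Walls of the same type do not cross. So a point of $I$ is determined by the numbers of walls of each of the four types which separate it from $x$, and each number is at most $8\ell$.

If $k$ distinct mirrors meet, then $k\le4$ and their intersection lies over a face of $\Box$ of dimension at most $4-k$. (The dimension is $2$ for $k=1$, at most $1$ for $k=2$, and $0$ for $k\ge3$.) The intersection is convex and is crossed by walls of at most $4-k$ types. So it contains at most $(8\ell+1)^{4-k}$ points of $I$.

Each chamber in $[x,y]$ contains some $f\in I$, and for all $D$ it projects within $c$ of the geodesic from $\pi_D(x)$ to $\pi_D(y)$. By (P2) there is a constant $M$ such that
\[
\sharp[x,y]\le M\sum_{f\in I}\prod_{D\supseteq f}(1+w_D)\le M\sum_{k=0}^4\Big(\sum_Dw_D\Big)^k(8\ell+1)^{4-k}.
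\]
This is $O(\ell^4)$ by Lemma \ref{sum}. By Theorem \ref{growth}, the rank is at most $4$.

For the lower bound, let $g_r=\prod_{i=1}^4(x_iy_i)^r$, so that $2r\le|g_r|\le8r$. Project to the product $T^4$ of the trees of the four mirrors $\X_{q_i}$. The image of $W$ is $c$-dense. So every point of the box spanned by the images of $1$ and $g_r$ is within $2c$ of the image of $[1,g_r]$. This box has four sides of length $2r$, so $\sharp[1,g_r]$ is at least a positive constant times $r^4$. By Theorem \ref{growth}, the rank exceeds $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $G=G_8$, and combine Propositions \ref{develop}, \ref{coarsemedian} and \ref{rank} with Corollary \ref{analytic}.
\end{proof}

\section{Amalgams and strong property (T)}\label{applications}

\subsection{Splitting the cube}

\begin{proof}[Proof of Theorem \ref{amalgam}]
Let $G=G_8$. By Lemma \ref{geometric}, the cube stabilisers act geometrically on products of trees. So they are finitely presented and weakly amenable \cite{GH,Mi}. It follows that every $H_f$ is finitely presented, and that $H_f$ has the AP when $f$ is a vertex. On the other hand, $H_\Box=G$ does not have the AP.

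Choose a minimal face $f$ such that $H_f$ does not have the AP. Let $f_0,f_1$ be opposite facets of $f$, separated by a hyperplane $h$ of $\X_f$. The hyperplanes of $\X_f$ of the same type as $h$ are disjoint, so they are dual to a tree. The group $H_f$ acts on this tree with an edge as strict fundamental domain, and with vertex groups $H_{f_0}$ and $H_{f_1}$. Thus
\[
H_f=H_{f_0}*_NH_{f_1},
\]
where $N$ is the stabiliser of $h$. Both factors have the AP, by minimality. The group $N$ is finitely generated, since it acts cocompactly on the connected complex $h$ with finitely generated stabilisers.
\end{proof}

\subsection{An acylindrically hyperbolic quotient}

Now let $G=G_{12}$. We seek a quotient in which $W$ becomes the whole group. The four extra vertices of $\Lambda_{12}$ make this possible.

\begin{lem}\label{suitable}
The subgroup $W\le G_{12}$ satisfies the hypotheses of Theorem \ref{hull}.
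\end{lem}

\begin{proof}
Since $x_5$ and $y_5$ are not adjacent, we have
\[
W=\ang{\Lambda\setminus\{y_5\}}*_N\ang{\Lambda\setminus\{x_5\}},\qquad N=\ang{\Lambda\setminus\{x_5,y_5\}}.
\]
Let $R$ be the Bass--Serre tree. The groups $E_{13},E_{23}$ fix one end of its base edge, and $E_{14},E_{24}$ fix the other.

The element $g=x_5y_5x_0y_0$ is hyperbolic on $R$, and its axis contains the base edge. We have $g^2N=kN$, where $k=x_5y_5x_0y_0x_5y_5$. Suppose that $pk=kp'$ for reduced words $p,p'$ in $N$. Both sides are reduced, because $x_0,y_0,x_5,y_5$ are pairwise non-adjacent. By the normal form theorem for graph products, each syllable of $p$ can then be shuffled across all of $k$. No vertex is adjacent to all of $x_0,y_0,x_5,y_5$, so $p=1$. Thus a segment of the axis has trivial pointwise stabiliser, and $g$ is WPD for the action of $W$ on $R$ \cite[Corollary 4.3]{MO15}.

Let $v_0$ be the vertex $\emptyset$ of $\Box$, whose stabiliser is $W$. Attach a copy $R_v$ of $R$ equivariantly to each vertex $v\in Gv_0$. The hyperplanes of type $e$ bordering $\{v_0\}$ correspond to the cosets of $E_e$ in $W$. Send $h_e$ to the end of the base edge specified above for $E_e$, and extend equivariantly. This gives each hyperplane bordering $\{v\}$ a position in $R_v$.

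For distinct $u,v\in Gv_0$, let $\pi_v(u)$ be the set of positions of those hyperplanes bordering $\{v\}$ which separate $u$ from $v$. By Lemma \ref{border}, this set is non-empty and has diameter at most $1$. By the same lemma, $d_v(u,w)\le2$ whenever $u$ and $w$ lie in a convex set avoiding $v$.

Apply this to the two sides of a hyperplane separating $u$ from $v$ to get
\[
\min\{d_v(u,w),d_u(v,w)\}\le2.
\]
Apply it to the interval between $u$ and $w$, which is finite, to see that $d_v(u,w)>2$ for only finitely many $v$. So Theorem \ref{bbf} gives an action of $G$ on a quasi-tree containing the $R_v$, in which $g$ is loxodromic.

Fix $r$, and two points on the axis of $g$ which are sufficiently far apart. If $\gamma\in G$ moves both by at most $r$, then $\gamma R_{v_0}$ has a large projection to $R_{v_0}$, so $\gamma\in W$. Hence $g$ is WPD for the action of $G$.

Finally, let $F\le G$ be a finite subgroup normalised by $W$. Its fixed set in $\X$ is non-empty, convex and $W$-invariant. So the nearest point of this set to $v_0$ is fixed by $W$. As $W$ fixes no edge at $v_0$, that point is $v_0$, and $F\le W$. The fixed subtree of $F$ in $R$ is non-empty and $g$-invariant, so it contains the axis of $g$. Therefore $F=1$. Clearly $W$ is not virtually cyclic.
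\end{proof}

\begin{proof}[Proof of Theorem \ref{strongT}]
By Lemma \ref{suitable} and Theorem \ref{hull}, there is a finitely presented acylindrically hyperbolic quotient $\overline G$ of $G_{12}$ onto which $W$ surjects. The fixed point statement follows from Corollary \ref{analytic}(3).

Give $\overline G$ the word length defined by the images of our generators, so that the quotient map induces contractions $\mathcal C_{s,C}(G_{12})\to\mathcal C_{s,C}(\overline G)$. Take $s$ as in Corollary \ref{analytic}(2). For each $C$, the images $\bar\nu_n$ of $\nu_n$ converge to a real element $P$ with $gP=P$ for all $g\in\overline G$.

Our class of representations is closed under passing to $g\mapsto\pi(g^{-1})^*$, so the involution of $\mathcal C_{s,C}(\overline G)$ is isometric. Each $\bar\nu_n^*$ is a probability measure, so $P^*P=\lim\bar\nu_n^*P=P$. Hence $P$ is a self-adjoint idempotent. In each representation, $\pi(P)$ takes values in the invariant vectors and fixes each of them. So $\overline G$ has strong property (T).
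\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} J. Behrstock and Y. Minsky, Centroids and the rapid decay property in mapping class groups, \emph{J. Lond. Math. Soc.} 84 (2011).

\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{BDR} I. Bondarenko, D. D'Angeli and E. Rodaro, The lamplighter group $\Z_3\wr\Z$ generated by a bireversible automaton, \emph{Comm. Algebra} 44 (2016).

\bibitem{Bo13} B. H. Bowditch, Coarse median spaces and groups, \emph{Pacific J. Math.} 261 (2013).

\bibitem{Bo14} B. H. Bowditch, Embedding median algebras in products of trees, \emph{Geom. Dedicata} 170 (2014).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BMo} M. Burger and S. Mozes, Lattices in product of trees, \emph{Publ. Math. IH\'ES} 92 (2000).

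\bibitem{Dy} K. Dykema, Exactness of reduced amalgamated free product $C^*$-algebras, \emph{Forum Math.} 16 (2004).

\bibitem{Ge} A. Genevois, \emph{Cubical-like geometry of quasi-median graphs and applications to geometric group theory}, PhD thesis, Aix-Marseille, 2017.

\bibitem{GH} E. Guentner and N. Higson, Weak amenability of CAT(0)-cubical groups, \emph{Geom. Dedicata} 148 (2010).

\bibitem{HK} U. Haagerup and J. Kraus, Approximation properties for group $C^*$-algebras and group von Neumann algebras, \emph{Trans. Amer. Math. Soc.} 344 (1994).

\bibitem{HdL} U. Haagerup and T. de Laat, Simple Lie groups without the approximation property, \emph{Duke Math. J.} 162 (2013).

\bibitem{Ha} T. Haettel, Higher rank lattices are not coarse median, \emph{Algebr. Geom. Topol.} 16 (2016).

\bibitem{Hu} M. Hull, Small cancellation in acylindrically hyperbolic groups, \emph{Groups Geom. Dyn.} 10 (2016).

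\bibitem{Ki} H. Kim, Coarse median property of virtually nilpotent groups, arXiv:2606.02284.

\bibitem{dLdS} T. de Laat and M. de la Salle, Actions of higher rank groups on uniformly convex Banach spaces, preprint, 2023.

\bibitem{La} V. Lafforgue, Un renforcement de la propri\'et\'e (T), \emph{Duke Math. J.} 143 (2008).

\bibitem{LdS} V. Lafforgue and M. de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property, \emph{Duke Math. J.} 160 (2011).

\bibitem{LM} H. Lajoinie-Mazel, Strong property (T) and relatively hyperbolic groups, preprint.

\bibitem{LSW} J. L\'ecureux, M. de la Salle and S. Witzel, Strong property (T), weak amenability and $\ell^p$-cohomology in $\widetilde A_2$-buildings, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

\bibitem{MO15} A. Minasyan and D. Osin, Acylindrical hyperbolicity of groups acting on trees, \emph{Math. Ann.} 362 (2015).

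\bibitem{MO19} A. Minasyan and D. Osin, Acylindrically hyperbolic groups with exotic properties, \emph{J. Algebra} 522 (2019).

\bibitem{Mi} N. Mizuta, A Bo\.zejko--Picardello type inequality for finite-dimensional CAT(0) cube complexes, \emph{J. Funct. Anal.} 254 (2008).

\bibitem{NR} G. Niblo and L. Reeves, Groups acting on CAT(0) cube complexes, \emph{Geom. Topol.} 1 (1997).

\bibitem{NWZ4} G. Niblo, N. Wright and J. Zhang, A four point characterisation for coarse median spaces, \emph{Groups Geom. Dyn.} 13 (2019).

\bibitem{NWZ} G. Niblo, N. Wright and J. Zhang, Coarse median algebras: the intrinsic geometry of coarse median spaces and their intervals, \emph{Selecta Math.} 27 (2021); arXiv:1802.02499.

\bibitem{Op} I. Oppenheim, Banach property (T) for $\mathrm{SL}_n(\Z)$ and its applications, \emph{Invent. Math.} 234 (2023).

\bibitem{Os} D. Osin, Acylindrically hyperbolic groups, \emph{Trans. Amer. Math. Soc.} 368 (2016).

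\bibitem{Oz} N. Ozawa, Weak amenability of hyperbolic groups, \emph{Groups Geom. Dyn.} 2 (2008).

\bibitem{dlS} M. de la Salle, Strong property (T) for higher-rank lattices, \emph{Acta Math.} 223 (2019).

\bibitem{SS} R. Skipper and B. Steinberg, Lamplighter groups, bireversible automata, and rational series over finite rings, \emph{Groups Geom. Dyn.} 14 (2020).

\bibitem{SW} J. \v Spakula and N. Wright, Coarse medians and Property A, \emph{Algebr. Geom. Topol.} 17 (2017).

\bibitem{Ve} I. Vergara, An invitation to weak amenability, after Cowling and Haagerup, arXiv:2404.05513.

\bibitem{Wi} D. Wise, Complete square complexes, \emph{Comment. Math. Helv.} 82 (2007).

\bibitem{Yu} G. Yu, Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces, \emph{Geom. Funct. Anal.} 15 (2005).

\end{thebibliography}

\end{document}
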